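\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\ka}{\Bbbk}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\vol}{\operatorname{vol}}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem*{notation}{Notation}

\title{Noether's problem for $\PSL_2(\mathbb{F}_{11})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\ka$ be a field of characteristic zero containing $\sqrt{-11}$, and let $G=\PSL_2(\mathbb{F}_{11})$ act on $\Pro^4_{\ka}$ through a five-dimensional irreducible representation. We prove that $\Pro^4_{\ka}/G$ is rational over $\ka$. Consequently, Noether's problem for $G$ has a positive answer over $\ka$, and in particular over $\C$.
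\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group and $\ka(G)$ be the field of invariants of its regular representation over a field $\ka$. Noether's problem asks whether $\ka(G)$ is purely transcendental over $\ka$. The answer can be negative even for $\ka=\C$ (see \cite{Sal}). Over $\C$ it is positive if $G$ has a faithful representation of dimension at most $3$, by Castelnuovo's criterion. Many groups acting in dimension $4$ are treated in \cite{Pro}, and for recent work on alternating groups see \cite{Sca}, \cite{Alt}. For the simple groups $\PSL_2(\mathbb{F}_p)$ the following is known.

\begin{theorem}[{\cite{Mae}, \cite{Mes}}]
If $G=\PSL_2(\mathbb{F}_p)$ with $p=5$ or $p=7$ then $\Q(G)$ is purely transcendental over $\Q$.
\end{theorem}

Both of these groups act faithfully on $\C^3$. The next group $\PSL_2(\mathbb{F}_{11})$ has no faithful complex representation of dimension less than $5$. Its invariants in dimension $5$ were studied by Klein \cite{Kle} and computed by Adler \cite{Ad92}, but we know of no earlier proof that their field is even stably rational. Our main result is the following.

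\begin{theorem}
\label{main}
Let $\ka$ be a field of characteristic zero containing $\sqrt{-11}$, let $G=\PSL_2(\mathbb{F}_{11})$, and let $V$ be an irreducible five-dimensional representation of $G$ over $\ka$. Then $\Pro(V)/G$ is $\ka$-rational. The fields $\ka(V)^G$ and $\ka(G)$ are purely transcendental over $\ka$.
\end{theorem}

The field $\Q(\sqrt{-11})$ is the character field of $V$, so the first assertion covers all fields of characteristic zero over which $V$ exists. We do not decide whether $\Q(G)$ is rational.

To prove Theorem \ref{main} we extract a divisor over the singular surface of $\Pro^4/G$ and run the minimal model program. It contracts the divisor of an invariant of degree $23$. On the resulting Fano fourfold, three invariants of degree $24$ define a fibration into rational surfaces over $\Pro^2$, and a surface created by one of the flips is a section of it. Only this flip has to be described explicitly. The others are controlled by an inequality between intersection numbers.

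For quotients of surfaces, the combination of the minimal model program with Iskovskikh's rationality criterion was used by Trepalin \cite{Tre}. We also use the two-ray game \cite{Cor}, the valuations of Ito and Reid \cite{IR}, the counting of flipped surfaces by discrepancies \cite{KMM}, and the description of flips by $\Gm$-actions \cite{Tha}.

The paper is organized as follows. Section 2 collects facts about surfaces, the group $G$ and the quotient. In Section 3 we compute intersection numbers on a partial resolution of the quotient. In Section 4 we construct the required invariants and the chart containing the section. In Section 5 we contract the divisor of degree $23$. In Section 6 we study the fibration and prove Theorem \ref{main}.

\begin{notation}
We work over $\C$ unless another field is specified. The component of degree $d$ of a graded space $M$ is $M_d$. We put $t_+=\max(t,0)$. The dihedral group of order $2N$ is denoted by $\mathfrak{D}_{2N}$, and $\mathfrak{D}_2$, $\mathfrak{D}_4$ are the group of order $2$ and the Klein four-group.
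\end{notation}

\section{Preliminaries}

\subsection{Rational surfaces}

We need one direction of the rationality criterion.

\begin{theorem}[{\cite[Chapter 4]{Isk}}]
\label{crit}
A del Pezzo surface of degree at least $5$ over a perfect field $K$ is $K$-rational if it has a $K$-point.
\end{theorem}

\begin{corollary}
\label{surf}
Let $S$ be a smooth projective geometrically irreducible surface over a field $K$ of characteristic zero with $S(K)\ne\varnothing$. Let $M$ be a base point free linear system on $S$ such that $M^2>0$ and a general member of $M$ has genus $0$. Then $S$ is $K$-rational.
\end{corollary}

\begin{proof}
One has $(K_S+M)\cdot M=-2$, so $K_S+M$ is not pseudoeffective. The $(K_S+M)$-minimal model program contracts only $(-1)$-curves orthogonal to $M$. Thus we may assume that $S$ is a Mori fibre space on which $-(K_S+M)$ is relatively ample. If $S$ is a conic bundle then $M$ has degree $1$ on the fibres. Hence there is a section, the base has genus $0$ and a $K$-point, and $S$ is $K$-rational. Otherwise $-K_S\equiv\lambda M$ with $\lambda>1$. Then $S$ is a del Pezzo surface of degree $8$ or $9$, and Theorem \ref{crit} applies.
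\end{proof}

\subsection{The group}

Let $V=\C^5$ have coordinates $v,w,x,y,z$. The elements of $\mathrm{SL}(V)$ preserving
$$
f_3=v^2w+w^2x+x^2y+y^2z+z^2v
$$
form a group $G\cong\PSL_2(\mathbb{F}_{11})$ of order $660$ (see \cite{Kle}, \cite{Ad78}). It contains the cyclic permutation of the coordinates and the diagonal element of order $11$ with exponents $(1,9,4,3,5)$. Hence the invariant Hermitian form is the standard one. Since $f_3$ has real coefficients, the same formula defines an invariant cubic on $V^*$.

Put $R=\C[V]^G$. This ring is factorial because $G$ is perfect. One has $R_1=R_2=0$ and $R_3=\C f_3$ (see \cite{Ad92}).

Table \ref{elements} lists the eigenvalues $e^{2\pi i\alpha_j/r}$, where $0<\alpha_j\leqslant r$, of the elements of order $r>1$. The last column gives the least age of such an element at a fixed point in $\Pro^4$.

\begin{table}[ht]
\caption{}\label{elements}
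\begin{tabular}{|c|c|c|c|}
\hline
$r$ & $(\alpha_j)$ & $\sum\alpha_j/r$ & Least age\\
\hline
$2$ & $(2,2,2,1,1)$ & $4$ & $1$\\
$3$ & $(3,1,1,2,2)$ & $3$ & $4/3$\\
$5$ & $(5,1,2,3,4)$ & $3$ & $2$\\
$6$ & $(6,1,2,4,5)$ & $3$ & $5/3$\\
$11$ & $(1,9,4,3,5)$ & $2$ & $17/11$\\
$11$ & $(10,2,7,8,6)$ & $3$ & $14/11$\\
\hline
\end{tabular}
\end{table}

Each of the last two rows is one conjugacy class. The $55$ involutions are conjugate. An involution $\sigma$ fixes in $\Pro^4$ the plane $\Pi_\sigma=\Pro(V^\sigma)$ and a line, and all invariants of odd degree vanish on this line.

From the table and the list of subgroups of $G$ one finds the nontrivial stabilizers of nonzero vectors. They are $55$ groups $\mathfrak{D}_2$, $55$ groups $\mathfrak{D}_4$, $66$ groups $\mathfrak{D}_{10}$ and $55$ groups $\mathfrak{D}_{12}$, with fixed subspaces of dimension $3$, $2$, $1$ and $1$ respectively.

\begin{theorem}[{\cite{Kle}, see also \cite{AR}}]
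\label{curve}
The modular curve $X(11)$ has a $G$-equivariant embedding in $\Pro^4$ as a curve of degree $20$. Its points with stabilizers of order $11$, $3$ and $2$ form orbits of length $60$, $220$ and $330$ respectively.
\end{theorem}

In particular, this curve contains the point $(1:0:0:0:0)$.

\subsection{Singularities}

The group $G$ contains no reflections. By Table \ref{elements} and the Reid--Tai criterion, the quotient $X=\Pro^4/G$ has canonical singularities. The form $\Omega=dv\wedge dw\wedge dx\wedge dy\wedge dz$ generates the canonical sheaf of $V/G$.

Give $v,w,x,y,z$ the \emph{weights} $1,9,4,3,5$. All monomials of an invariant have weight divisible by $11$. For $f\in R$ let $11\nu(f)$ be the least of these weights. This defines a valuation $\nu$ of $\C(V)^G$.

\begin{lemma}[{cf. \cite{IR}}]
\label{val}
A prime divisor over $V/G$ with centre at the origin and with log discrepancy $2$ defines the valuation $\nu$.
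\end{lemma}

\begin{proof}
Extend its valuation to a valuation $\mu$ of $\C(V)$ without rescaling. The log discrepancy of $\mu$ over $V$ is also $2$. The inertia group is cyclic of some order $r$. Choose the generator which acts on the normal direction by $e^{2\pi i/r}$, and let $t_j$ be its eigencoordinates, with exponents $\alpha_j$. Then $\mu(t_j)$ is positive and congruent to $\alpha_j/r$ modulo $\mathbb{Z}$. Therefore
$$
2\geqslant\sum\mu(t_j)\geqslant\sum\alpha_j/r,
$$
and the first inequality is an equality only if $\mu$ is monomial in the $t_j$. The last sum is $5$ for $r=1$, and for $r>1$ it is given in Table \ref{elements}. The lemma follows.
\end{proof}

\subsection{Quotients}

The class group of $X$ is generated by a class $A$ with $H^0(X,dA)=R_d$. At a general point of the image of $\Pi_\sigma$ the variety $X$ has a transversal singularity $A_1$, and $A$ is Cartier. By \cite[Corollary 1.4.3]{BCHM} there is a projective birational morphism $Y\to X$, with $Y$ being $\Q$-factorial, whose only exceptional divisor $E$ is the one resolving this singularity.

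The variety $Y$ has canonical singularities and Picard number $2$. The divisor $-E$ is ample over $X$, and $-K_Y\sim5A$ is nef and big. Hence $Y$ is a Mori dream space by \cite[Corollary 1.3.2]{BCHM}.

Let $I^{(k)}\subset R$ be the ideal of invariants of multiplicity at least $2k$ along the planes $\Pi_\sigma$. Multiplicities of invariants along these planes are even. Thus $I=I^{(1)}$ is the prime ideal of invariants vanishing on them, and
$$
H^0(Y,dA-kE)=I^{(k)}_d.
$$
We keep the letters $A$ and $E$ on other models of $Y$.

\begin{remark}
\label{torsor}
Let $Y'$ be isomorphic to $Y$ in codimension one. The $\Gm$-torsor defined by $A$ over the smooth locus of $Y'$ has function field $\C(V)^G$. Since $E$ is crepant, the form $\Omega$ has no zeros or poles on this torsor.
\end{remark}

\section{Intersection numbers}

\begin{proposition}
\label{numbers}
On $Y$ one has
$$
(sA-E)^4=\frac{s^4}{660}-2s^2+\frac{52}{3}s+\frac{677}{3}.
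$$
\end{proposition}

We reduce the computation to the stabilizers. For a subgroup $H\subset G$ let $Y_H\to\Pro^4/H$ be obtained by extracting the divisors over the planes $\Pi_\sigma$, $\sigma\in H$, and passing to the relatively ample model of $-E_H$, where $E_H$ is their sum. It exists by \cite{BCHM}, and $Y_G=Y$. Write
$$
(sA-E_H)^4=\frac{s^4}{|H|}-c_H(s),
$$
and put $c_N=c_H$ for $H\cong\mathfrak{D}_{2N}$.

\begin{lemma}
\label{local}
One has $c_G=c_6+c_5-\frac23c_2-c_1$.
\end{lemma}

\begin{proof}
The normalization of $Y_H$ in $\C(\Pro^4)$ is the relative $\Proj$ of $\bigoplus_k\bigcap_{\sigma}\mathcal{I}_{\Pi_\sigma}^{2k}$, where $\sigma$ runs over the involutions of $H$. Let $Z_H$ be the pullback of $E_H$ to a common resolution of all these varieties. Over a neighbourhood of $p\in\Pro^4$ it depends only on the planes through $p$. So there $Z_H=Z_{H\cap G_p}$, where $G_p$ is the stabilizer of a vector representing $p$.

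Let $P$ run over the nontrivial stabilizers of nonzero vectors, and define divisors $Z'_P$ by $Z_P=\sum_{P'\subset P}Z'_{P'}$. By induction on $|P|$, the divisor $Z'_P$ is supported over $\Pro(V^P)$. It follows that $Z_G=\sum Z'_P$.

A product of divisors $Z'_{P_1},\ldots,Z'_{P_j}$ vanishes unless $\bigcap V^{P_i}\ne0$. In that case assign it to the pointwise stabilizer of $\bigcap V^{P_i}$. Expanding $(sA-Z_H)^4$ we get polynomials $\kappa_P$ such that $|H|c_H=\sum_{P\subset H}\kappa_P$ whenever $H$ is a stabilizer or $H=G$. Writing $\kappa_N$ for $P\cong\mathfrak{D}_{2N}$, we have
$$
2c_1=\kappa_1,\quad 4c_2=3\kappa_1+\kappa_2,\quad 10c_5=5\kappa_1+\kappa_5,\quad 12c_6=7\kappa_1+3\kappa_2+\kappa_6,
$$
and $660c_G=55(\kappa_1+\kappa_2+\kappa_6)+66\kappa_5$. It remains to eliminate the $\kappa_N$.
\end{proof}

\begin{lemma}
\label{dihedral}
One has
\begin{align*}
c_1&=12s^2-32s+24, & c_2&=18s^2-84s+111,\\
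c_5&=12s^2-32s-136, & c_6&=14s^2-\tfrac{220}{3}s+\tfrac{25}{3}.
\end{align*}
\end{lemma}

\begin{proof}
As a representation of $H\cong\mathfrak{D}_{2N}$, the space $V$ is $\C\oplus V_1\oplus V_2$, where the generating rotation acts on the plane $V_j$ through the angle $2\pi j/N$. A form of degree $d$ on $V$ is the same as a collection of forms on $\Pro(V_1)\times\Pro(V_2)$ of bidegrees $(m,n)$ with $m+n\leqslant d$.

The planes of the $N$ reflections of $\mathfrak{D}_{2N}$ correspond to the points $(t,t^2)$ with $t^N=1$. For even $N$ there is one more involution, and multiplicity at least $2k$ along its plane means that $m\geqslant2k$. Let $\Sigma$ be the blowup of $\Pro^1\times\Pro^1$ at the $N$ points, with exceptional curves $e_i$. Let $\vol(m,n)$ be the volume of the class $(m,n)-2\sum e_i$. Counting sections, for large $s$ we get
$$
(sA-E_H)^4=\frac{4!}{2N}\iint_{m+n\leqslant s}\frac{\vol(m,n)}{2}\,dm\,dn,
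$$
where $m,n\geqslant0$, and $m\geqslant2$ for even $N$. Within this range the volume is given by Table \ref{volumes} in the indicated region, and is zero outside it.

\begin{table}[ht]
\caption{}\label{volumes}
\small
\begin{tabular}{|c|l|l|}
\hline
$N$ & Region & $\vol(m,n)$\\
\hline
$1$ & $m+n\geqslant2$ & $(2mn-4)+(2-m)_+^2+(2-n)_+^2$\\
\hline
$2$ & $m+2n\geqslant4$ & $(2mn-8)+\frac12(4-m)_+^2+2(2-n)_+^2$\\
\hline
$5$ & $m+n\geqslant6$, $m+3n\geqslant10$, & $(2mn-20)+5(2-m)_+^2+5(2-n)_+^2$\\
 & $3m+n\geqslant10$ & $\quad+(10-m-2n)_+^2+(10-2m-n)_+^2$\\
\hline
$6$ & $m+n\geqslant6$, $m+4n\geqslant12$ & $(2mn-24)+\frac32(4-m)_+^2+6(2-n)_+^2$\\
 & & $\quad+\frac12(12-m-2n)_+^2$\\
\hline
\end{tabular}
\end{table}

These formulas come from Zariski decompositions on $\Sigma$. The relevant curves are the $e_i$ and the proper transforms of the following curves:
\begin{itemize}
\item the fibres through the $N$ points; a fibre through one point gives a $(-1)$-curve and a fibre through two points gives a $(-2)$-curve;
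\item for $N=5$, the graphs $t_2=t_1^2$ and $t_1=t_2^{-2}$, which give $(-1)$-curves;
\item for $N=6$, the graph $t_2=t_1^2$, which gives a $(-2)$-curve.
\end{itemize}
In the indicated region our class is a nonnegative combination of these curves. Those which it meets negatively are disjoint. Its projection orthogonal to them meets all the listed curves nonnegatively, so it is the positive part. The square of this projection is the expression in the table. It vanishes on the slanted edges of the region, so there are no big classes beyond these edges.

The integrals of the summands in Table \ref{volumes} over the region are, in order,
\begin{align*}
N=1:&\quad \tfrac{s^4}{12}-2s^2+\tfrac{20}{3},\quad \tfrac83s-\tfrac{16}{3},\quad \tfrac83s-\tfrac{16}{3};\\
N=2:&\quad \tfrac{s^4}{12}-6s^2+\tfrac{64}{3}s-\tfrac{41}{3},\quad \tfrac43s-\tfrac{13}{3},\quad \tfrac{16}{3}s-19;\\
N=5:&\quad \tfrac{s^4}{12}-10s^2+348,\quad \tfrac{40}{3}s-120,\quad \tfrac{40}{3}s-120,\quad \tfrac83,\quad \tfrac83;\\
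N=6:&\quad \tfrac{s^4}{12}-14s^2+\tfrac{160}{3}s+168,\quad 4s-24,\quad 16s-168,\quad \tfrac{47}{3}.
\end{align*}
Adding them and multiplying by $6/N$ gives the lemma.
\end{proof}

Proposition \ref{numbers} follows from Lemmas \ref{local} and \ref{dihedral}.

\section{Invariants vanishing on the planes}

We shall need only the terms of least weight of some invariants. Put
$$
\xi=x/v^4,\qquad \eta=y/v^3,\qquad \zeta=z/v^5.
$$
These functions have weight $0$ and degrees $-3$, $-2$ and $-4$. The differential of a coordinate is given the same degree and weight as the coordinate.

\begin{lemma}
\label{forms}
There are invariants $f_5,f_6,f_7,f_8,f_9,f_{11}$ and invariant polynomial $1$-forms $\theta_7,\theta_8,\theta_8',\theta_9$ with rational coefficients, of the degrees shown by the subscripts, with the following property. The terms of weight $11$ of the $df_i$ and of these forms do not involve $dw$, and in the basis $v^{11}(d\xi,d\eta,d\zeta,dv/v)$ they are
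\begin{align*}
df_5&:\ \bigl(2\xi,\ 3\eta^2-\zeta,\ -\eta,\ 11(\xi^2-\eta\zeta+\eta^3)\bigr), & df_{11}&:\ (0,\ 0,\ 0,\ 11),\\
df_6&:\ (\eta,\ \xi,\ 0,\ 11\xi\eta), & \theta_7&:\ (0,\ \eta,\ 0,\ \zeta+5\eta^2),\\
df_7&:\ \bigl(0,\ 6\eta,\ 1,\ 11(\zeta+3\eta^2)\bigr), & \theta_8&:\ (0,\ 0,\ 0,\ \xi),\\
df_8&:\ (1,\ 0,\ 0,\ 11\xi), & \theta'_8&:\ (1,\ 0,\ 0,\ 0),\\
df_9&:\ (0,\ 1,\ 0,\ 11\eta), & \theta_9&:\ (0,\ 0,\ 0,\ \eta).
\end{align*}
\end{lemma}

\begin{proof}
Dots stand for terms of larger weight, and the indices $i,j$ run over the coordinates. The determinant of the matrix $(\frac12\partial_i\partial_jf_3)$ is the invariant
$$
f_5=3vwxyz+\sum_{\mathrm{cyclic}}(v^3x^2-v^3yz)=v^3x^2-v^3yz+v^2y^3+\ldots
$$
Substituting $df_3$ into the differential of the invariant cubic on $V^*$, we get an invariant vector field
$$
\delta=v^4\partial_x+4v^2xy\,\partial_w+\ldots
$$
Put
\begin{align*}
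f_6&=\tfrac16\delta f_3=v^4xy+\ldots, & f_8&=\tfrac12\delta f_5=v^7x+\ldots,\\
f_9&=\delta f_6=v^8y+\ldots, & f_{11}&=\delta f_8=v^{11}+\ldots
\end{align*}
The invariant forms $\sum\delta_i\,d(\partial_if_5)$ and $\sum\delta_i\,d(\partial_if_6)$ begin with $2v^4d(v^3x)$ and $v^4d(v^4y)$, that is, with $2(1,0,0,7\xi)$ and $(0,1,0,7\eta)$. Their linear combinations with $df_8$ and $df_9$ give $\theta_8$, $\theta_8'$ and $\theta_9$.

Let $(q_{ij})$ be the adjugate matrix of $(\frac12\partial_i\partial_jf_3)$. It is symmetric, and its entries are obtained by cyclic permutations from
\begin{align*}
q_{xx}&=v^2y^2-v^3z+vwxz-wxy^2-xz^3,\\
q_{xy}&=v^3x-vwx^2+x^2z^2+vwyz,\\
q_{vx}&=v^2wz-vwy^2-x^2yz.
\end{align*}
Put
$$
f_7=-\tfrac12\sum q_{ij}\,\partial_i\partial_jf_5,\qquad \theta_7=-\tfrac16\sum q_{ij}\,d(\partial_i\partial_jf_5).
$$
Only the terms of weight at most $8$ in the $q_{ij}$ can contribute to weight $11$. These are $v^2y^2-v^3z$ in $q_{xx}$, $-v^3y$ in $q_{yy}$, $v^3x$ in $q_{xy}$ and $v^2y^2$ in $q_{yz}$. We obtain
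$$
f_7=v^6z+3v^5y^2+\ldots,\qquad \theta_7=v^5y\,dy+(v^5z+2v^4y^2)\,dv+\ldots,
$$
as required.
\end{proof}

For invariant polynomial $1$-forms $\omega_1,\ldots,\omega_4$ define an invariant by
$$
df_3\wedge\omega_1\wedge\ldots\wedge\omega_4=[\omega_1,\ldots,\omega_4]\,\Omega.
$$
It belongs to $I$, since at a point of $V^\sigma$ the five covectors lie in the three-dimensional space $(V^*)^\sigma$.

For $g\in I$ write its part of weight $33$ as $v^{33}\overline g$. If the $\omega_i$ are taken from Lemma \ref{forms} then $g=[\omega_1,\ldots,\omega_4]$ has no terms of smaller weight. Since $df_3$ contains $v^2dw$, the polynomial $\overline g$ is, up to sign, the determinant of the four corresponding rows.

\begin{lemma}
\label{sections}
There are elements $\Delta\in I_{23}$, $a_0,a_1,a_2\in I_{24}$, $b_0,\ldots,b_3\in I_{25}$ and $\Phi\in I_{33}$ with rational coefficients such that $\overline\Delta\ne0$, $\overline\Phi=1$, $\nu(\Phi)=3$ and
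$$
(\overline a_0,\overline a_1,\overline a_2)=\xi\cdot(\xi^2,\eta^3,\eta\zeta),\qquad
(\overline b_0,\overline b_1,\overline b_2)=\eta\cdot(\xi^2,\eta^3,\eta\zeta),\qquad \overline b_3=\zeta^2.
$$
\end{lemma}

\begin{proof}
Take linear combinations of the invariants in Table \ref{brackets}.
\end{proof}

\begin{table}[ht]
\caption{}\label{brackets}
\begin{tabular}{|c|l|l|}
\hline
Degree & $g$ & $\pm\overline g$\\
\hline
$23$ & $[df_5,df_6,df_7,\theta_7]$ & $2\xi^2\zeta$ modulo $\eta$\\
\hline
$24$ & $[df_5,df_6,\theta_7,\theta_8]$ & $\xi\eta^3$\\
$24$ & $[df_5,df_6,\theta_7,\theta_8']$ & $\xi\eta(\zeta-6\eta^2)$\\
$24$ & $[df_5,df_6,df_7,\theta_8]$ & $\xi(2\xi^2+\eta\zeta-9\eta^3)$\\
\hline
$25$ & $[df_5,df_6,\theta_8,\theta_8']$ & $\xi^2\eta$\\
$25$ & $[df_5,df_6,\theta_7,\theta_9]$ & $\eta^4$\\
$25$ & $[df_5,df_6,df_7,\theta_9]$ & $\eta(2\xi^2+\eta\zeta-9\eta^3)$\\
$25$ & $[df_5,df_7,\theta_7,\theta_8']$ & $\zeta^2$ modulo $\eta$\\
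\hline
$29$ & $[df_5,df_7,df_8,df_{11}]$ & $11(\zeta-9\eta^2)$\\
$30$ & $[df_5,df_7,df_9,df_{11}]$ & $22\xi$\\
$31$ & $[df_5,df_8,df_9,df_{11}]$ & $11\eta$\\
$33$ & $[df_7,df_8,df_9,df_{11}]$ & $11$\\
\hline
\end{tabular}
\end{table}

Consider the graded ring
$$
B=\bigcup_{k\geqslant0}\Phi^{-k}I^{(k)}\subset R[\Phi^{-1}].
$$
It is a ring of $\Gm$-invariants in a localization of the Cox ring of $Y$. So $U=\operatorname{Spec}B$ is a normal affine fivefold with an action of $\Gm$. Let $n_2,n_3,n_4\in B$ be the invariants of degrees $31,30,29$ from Table \ref{brackets} divided by $\Phi$. Then $\deg n_i=-i$.

\begin{proposition}
\label{chart}
There is a $\Gm$-fixed point $o\in U$ at which the equivariant morphism
$$
(f_3,f_{11},n_2,n_3,n_4)\colon U\to\A^5
$$
is \'etale.
\end{proposition}

\begin{proof}
Put $p=(1,0,0,0,0)$. Since $f_{11}(p)\ne0$, the invariant $f_{11}$ has at most $220$ zeros on the curve of Theorem \ref{curve}. So it does not vanish on the orbit of length $330$. As $f_{11}$ has odd degree, this orbit lies on the planes $\Pi_\sigma$ and not on the fixed lines. By B\'ezout's theorem an element of $I^{(k)}_d$ vanishes on the curve whenever $20d<330\cdot2k$, that is, whenever $d<33k$.

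One has $\Phi(p)\ne0$. Therefore $\Phi\notin I^{(2)}$, the vector $p$ defines a point of $U$, and all elements of negative degree of $B$ vanish at this point. Hence the limit $o=\lim_{t\to0}tp$ exists in $U$.

The equation $\Phi=0$ defines on $U$ a single prime divisor, which corresponds to $E$. Its complement is open in $V/G$. Thus $\Omega$ has no zeros or poles on $U$, and the Jacobian
$$
J=df_3\wedge df_{11}\wedge dn_2\wedge dn_3\wedge dn_4/\Omega
$$
belongs to $B$. Its degree is $3+11-2-3-4-5=0$, so $J(o)=J(p)$. By Lemma \ref{forms} and Table \ref{brackets} the five differentials at $p$ are nonzero multiples of $dw$, $dv$, $dy$, $dx$ and $dz$. Therefore $J(o)\ne0$.

The five vector fields dual to these differentials are regular near $o$, because $U$ is normal. By the Nagata--Zariski--Lipman theorem \cite[Theorem 30.1]{Mat} the completed local ring of $o$ is $\C[[f_3,f_{11},n_2,n_3,n_4]]$.
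\end{proof}

By Luna's fundamental lemma \cite{Lun}, a saturated neighbourhood of $o$ is obtained from $\A^5$ by an \'etale base change of $\A^5/\!/\Gm$. In particular,
$$
W=\{u\in U\mid \lim_{t\to\infty}tu=o\}
$$
lies in the smooth locus of $U$ and is an affine space with coordinates $n_2,n_3,n_4$. All elements of positive degree of $B$ vanish on $W$.

\begin{corollary}
\label{restrict}
One has $\C[W]=\C[\xi,\eta,\zeta]$, and $(g/\Phi)|_W=\overline g$ for $g\in I$. If $g\in I$ is homogeneous and $\overline g\ne0$ then $g$ is irreducible in $R$ and $g\notin I^{(2)}$.
\end{corollary}

\begin{proof}
The blowup of $W$ gives a divisor over the origin of $V/G$ with log discrepancy $2$. By Lemma \ref{val} its valuation is $\nu$. Hence restriction of elements of $B$ to $W$ is the same as taking the part of weight $0$. This gives the first assertion, since the functions $n_2,n_3,n_4$ restrict to nonzero multiples of $\eta$, $\xi$, $\zeta-9\eta^2$.

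If $g$ is reducible then $g=g'g''$ with $g'\in I$ and $\deg g''>0$, so $g/\Phi=(g'/\Phi)g''$ vanishes on $W$. If $g\in I^{(2)}$ then $g/\Phi=(g/\Phi^2)\Phi$ vanishes on $W$.
\end{proof}

\section{The minimal model program}

By Corollary \ref{restrict} the invariant $\Delta$ defines a prime divisor $D\sim23A-E$ on $Y$. In this section we prove the following.

\begin{proposition}
\label{contract}
There is a birational contraction $Y\dashrightarrow Y^*$ to a $\Q$-factorial projective variety of Picard number $1$ whose only exceptional divisor is $D$. On $Y^*$ the divisor $A$ is ample, $E\sim23A$ and $-K_{Y^*}\sim5A$.
\end{proposition}

Run the $D$-minimal model program on the Mori dream space $Y$. Since $D$ is a prime divisor, the program has no contractions of fibre type, and the only divisor it can contract is $D$. If it does so, we get $Y^*$. Assume therefore that it consists of flips
\begin{equation}
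\label{flips}
Y=Y_0\dashrightarrow Y_1\dashrightarrow\ldots\dashrightarrow Y_r
\end{equation}
and that $D$ is nef on $Y_r$. We shall get a contradiction.

The $i$-th flip $Y_{i-1}\to T_i\leftarrow Y_i$ is given by a class $\tau_iA-E$, which is the pullback of an ample class on $T_i$. Here $\tau_1>\ldots>\tau_r>23$. The divisor $A$ on $Y_{i-1}$ and the divisor $-A$ on $Y_i$ are ample over $T_i$. So these are flips of $K$-negative rays. By \cite[Lemma 3.38]{KM}, such a flip does not decrease discrepancies, and it strictly increases those of the divisors with centre in the flipped locus.

The chart $\Phi\ne0$ of $\Proj\bigoplus_kI^{(k)}_{33k}$ is $U/\!/\Gm$. Over this chart the models corresponding to $(33\pm\varepsilon)A-E$ are $\Proj\bigoplus_{d\geqslant0}B_{\pm d}$. Hence Proposition \ref{chart} shows that $33$ is one of the numbers $\tau_i$. Near the image $\overline o$ of $o$ the corresponding flip is, \'etale locally, the flip between the two quotients of $\A^5$ by $\Gm$ acting with weights
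\begin{equation}
\label{toric}
(3,11,-2,-3,-4).
\end{equation}
Its flipped locus over $\overline o$ is the surface $\Pro(2,3,4)$.

\begin{lemma}
\label{unique}
This surface is the only two-dimensional component of the flipped loci in \eqref{flips}.
\end{lemma}

\begin{proof}
Let $F\subset Y_i$ be such a component. Since $Y$ is canonical, $Y_i$ is terminal, and hence smooth, at the generic point of $F$. Blow up the preimage of $F$ in the torsor of Remark \ref{torsor}. We get a divisor over $V/G$ with log discrepancy $2$. The surface $F$ is covered by curves on which $A$ is negative, so all invariants of positive degree vanish on $F$. Thus the centre of the divisor is the origin, and its valuation is $\nu$ by Lemma \ref{val}.

It follows that the blowup of $F$ defines the restriction of $\nu$ to $\C(X)$. The discrepancy of this valuation is $1$ on $Y_i$ and less than $1$ on $Y_{i-1}$. This determines $i$, and $F$ is its centre on $Y_i$.
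\end{proof}

\begin{lemma}
\label{change}
There are numbers $\gamma_i\geqslant0$ such that the $i$-th flip changes the polynomial $(sA-E)^4$ by adding $-\gamma_i(s-\tau_i)^4$ if $\tau_i\ne33$, and by adding $\left(\frac1{792}-\gamma_i\right)(s-33)^4$ if $\tau_i=33$.
\end{lemma}

\begin{proof}
By Lemma \ref{unique} the flip is an isomorphism outside a finite subset of $T_i$. Hence the intersection numbers of $A$ and $\tau_iA-E$ which involve the latter class do not change. So the polynomial changes by a multiple of $(s-\tau_i)^4$, and the coefficient is the change of $A^4$.

Let $h\colon Y_{i-1}\to T_i$ be the flipping contraction, and let $m$ be large and divisible. On $Y_i$ the sheaf $\mathcal{O}(-mA)$ has no higher direct images. Its direct images from $Y_i$ and from $Y_{i-1}$ coincide, and the fibres of $h$ have dimension at most $2$. Therefore
$$
\chi(Y_i,-mA)-\chi(Y_{i-1},-mA)=\operatorname{length}R^1h_*\mathcal{O}(-mA)-\operatorname{length}R^2h_*\mathcal{O}(-mA).
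$$
It suffices to show that the first length is $m^4/(4!\cdot792)+o(m^4)$.

Replace $T_i$ by a small affine neighbourhood of a point $t\ne\overline o$ of the finite subset. Both $Y_{i-1}$ and $Y_i$ are Cohen--Macaulay. The fibre over $t$ has codimension at least $2$ in $Y_{i-1}$, and codimension $3$ in $Y_i$. Hence
$$
H^1(Y_{i-1},-mA)\subset H^1(T_i\setminus\{t\},-mA)=H^1(Y_i,-mA)=0.
$$
So only $\overline o$ contributes.

By \eqref{toric} the stalk at $\overline o$ is the part of degree $-m$ of
$$
H^1(\A^5\setminus\{f_3=f_{11}=0\},\mathcal{O}).
$$
It has a basis of monomials in $f_3^{-1},f_{11}^{-1},n_2,n_3,n_4$ of degree $-m$ which contain both $f_3^{-1}$ and $f_{11}^{-1}$. Their number is asymptotically $m^4/(4!\cdot3\cdot11\cdot2\cdot3\cdot4)$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{contract}]
Put $u_i=\tau_i-23>0$. By Proposition \ref{numbers} and Lemma \ref{change}, on any $Y_j$ which follows the flip \eqref{toric} one has
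\begin{equation}
\label{poly}
(D+tA)^4=\frac{t^4+32t^3+1284t^2-2152t+1066}{360}-\sum_{i\leqslant j}\gamma_i(t-u_i)^4.
\end{equation}
Since $D$ is nef on $Y_r$, we get
\begin{equation}
\label{first}
\sum_i\gamma_iu_i^4\leqslant\frac{1066}{360}.
\end{equation}

Now let $Y_j$ be the model obtained by performing all flips with $u_i>\frac23$. On it $L=D+\frac23A$ is nef and big. The divisors $D$ and $3A$ are effective, so $0\leqslant\frac23L^3\cdot A\leqslant L^4$. By the Hodge index theorem
$$
\tfrac23(L^2\cdot A^2)\,L^4\leqslant\tfrac23(L^3\cdot A)^2\leqslant(L^3\cdot A)\,L^4.
$$
Hence $L^2\cdot A\cdot D\geqslant0$. The first summand of \eqref{poly} contributes $-538/360$, $214/360$ and $8/360$ to $D^3\cdot A$, $D^2\cdot A^2$ and $D\cdot A^3$ respectively. So the last inequality reads
\begin{equation}
\label{second}
\sum_i\gamma_iu_i\left(u_i-\tfrac23\right)_+^2\geqslant\frac{538-\frac43\cdot214-\frac49\cdot8}{360}=\frac29\cdot\frac{1121}{360}.
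\end{equation}
For $u\geqslant\frac23$ one has
$$
u^4-\tfrac92u\left(u-\tfrac23\right)^2=u\left(u-\tfrac12\right)(u-2)^2\geqslant0.
$$
Thus \eqref{first} and \eqref{second} imply $1121\leqslant1066$, a contradiction.
\end{proof}

\begin{corollary}
\label{extremal}
One has $I^{(k)}_d=0$ for $d<23k$, and $I^{(k)}_{23k}=\C\Delta^k$.
\end{corollary}

\begin{proof}
The space $I^{(k)}_d$ embeds in $H^0(Y^*,(d-23k)A)$.
\end{proof}

\section{The fibration}

Consider the rational map
$$
\varphi=(a_0:a_1:a_2)\colon X\dashrightarrow\Pro^2.
$$
Let $X^\circ$ be the part of the smooth locus of $U$ given by $n_2=n_3\ne0$. It is a slice for the action of $\Gm$, because $n_2/n_3$ has degree $1$. So $X^\circ$ is smooth and birational to $X$. It contains the irreducible surface $W^\circ=W\cap X^\circ$.

\begin{lemma}
\label{section}
The map $\varphi$ restricts to a birational map $W^\circ\dashrightarrow\Pro^2$.
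\end{lemma}

\begin{proof}
By Corollary \ref{restrict} the function field of $W^\circ$ is $\C(\xi^2/\eta^3,\zeta/\eta^2)$, and the restriction of $\varphi$ is $(\xi^2/\eta^3:1:\zeta/\eta^2)$.
\end{proof}

\begin{lemma}
\label{big}
The linear system $M$ defined by $I^{(2)}_{48}$ gives a generically finite map on $X$.
\end{lemma}

\begin{proof}
The space $I^{(2)}_{48}$ contains $a_0I_{24}$ and $\Delta I_{25}$. So it suffices to show that the map
$$
\rho\colon X^\circ\dashrightarrow\Pro(I_{24}^*)\times\Pro(I_{25}^*)
$$
is generically finite. Assume that it is not.

Put $a=(a_0,a_1,a_2)$ and $b=(b_0,b_1,b_2)$. The components of the cross product $\beta=a\times b$ lie in $I^{(2)}_{49}$. They are linearly independent. Indeed, a linear relation has the form $a'b''=a''b'$, where $a',a''$ are independent combinations of the $a_i$ and $b',b''$ are the same combinations of the $b_i$. These four invariants are irreducible by Corollary \ref{restrict} and pairwise nonproportional, so the relation contradicts the factoriality of $R$. For the same reason $b_1b_3\ne b_2^2$. Up to a scalar, $\overline b_1\overline b_3=\overline b_2^{\,2}$ is the only quadratic relation between the $\overline b_i$. Hence $b_0,\ldots,b_3$ satisfy no quadratic relation.

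On the other hand $\overline a\times\overline b=0$. So the surface $\rho(W^\circ)$ is not dense in the image of $\rho$, and this image has dimension $3$. Lift $\rho$ to the normalization of the image, and pull back a local equation of the image of $W^\circ$ at its generic point. We find a prime divisor $\Psi\subset X^\circ$ which contains $W^\circ$ and is mapped to the closure of $\rho(W^\circ)$. The components of $\beta/\Phi^2$ vanish on $\Psi$, and so does $g/\Phi$ for every $g$ in $I_{24}$ or $I_{25}$ with $\overline g=0$.

By Corollary \ref{extremal} one has $I^{(3)}_{49}=0$, so $\Psi\ne E$. Thus $\Psi$ is the divisor of an irreducible invariant $\psi$, and $\beta=\psi\beta'$. The three components of $\beta'$ are linearly independent, and $a\cdot\beta'=b\cdot\beta'=0$. We use Corollary \ref{extremal} repeatedly.

If $\psi\notin I$ then $\deg\psi\geqslant3$, and the components of $\beta'$ lie in $I^{(2)}_d$ with $d\leqslant46$. If $\psi\in I^{(2)}$ then they lie in $R_d$ with $d\leqslant3$. Both cases are impossible, since these spaces have dimension at most $1$. Therefore $\psi$ and the components of $\beta'$ lie in $I$, and $\deg\beta'\geqslant24$. Moreover, $\overline\psi=0$, so $\psi$ is not proportional to $\Delta$ and $\deg\psi\geqslant24$. Two cases remain.

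Let $\deg\psi=25$. An element $g\in I_{24}$ with $\overline g=0$ is divisible by $\psi$, hence is zero. The $\overline a_i$ are all the monomials of degree $-9$ in $\xi,\eta,\zeta$, so the $a_i$ form a basis of $I_{24}$. Thus $\beta'=\Lambda a$ for a constant matrix $\Lambda$. The $a_i$ are algebraically independent by Lemma \ref{section}, so $a\cdot\beta'=0$ implies that $\Lambda$ is skew-symmetric.

Let $\deg\psi=24$. An element $g\in I_{25}$ with $\overline g=0$ lies in $\psi R_1=0$. The $\overline b_i$ are all the monomials of degree $-8$, so $b_0,\ldots,b_3$ form a basis of $I_{25}$. They satisfy no quadratic relation, so $b\cdot\beta'=0$ implies that $\beta'=\Lambda b$ for a constant skew-symmetric matrix $\Lambda$.

A skew-symmetric $3\times3$ matrix is singular. In both cases this contradicts the independence of the components of $\beta'$.
\end{proof}

\begin{lemma}
\label{genus}
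Let $C$ be a component of a general member of the mobile part of $M$ on a general fibre of $\varphi$. Then $C$ is a rational curve.
\end{lemma}

\begin{proof}
We work on $Y^*$. Two general combinations of the $a_i$ and a general member of $M$ give divisors $H_1\sim A$, $H_2\sim A$ and $H_3\sim2A$. By Bertini's theorem they are smooth and meet transversally at a general point of $C$.

Apply adjunction three times, each time passing to the normalization of the component containing $C$. The other components and the different form an effective $\Q$-divisor at each step (see \cite[Section 4.1]{Kol}). Therefore the normalization of $C$ has genus $g$ with
$$
2g-2\leqslant(K_{Y^*}+H_1+H_2+H_3)\cdot C=-A\cdot C<0.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The cubic $f_3$ has rational coefficients, so the subgroup $G\subset\mathrm{SL}_5(\overline\Q)$ is Galois invariant. Hence $R$, the ideals $I^{(k)}$ and the variety $X$ are defined over $\Q$. Denote the resulting form of $X$ by $X_\Q$. The objects $\varphi$, $M$, $U$, $o$ and $W^\circ$ are also defined over $\Q$.

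Let $K=\Q(\Pro^2)$, and let $S$ be a smooth projective model of the generic fibre of $\varphi$ on which the mobile part of $M$ has no base points. By Lemma \ref{section} the surface $W^\circ$ gives a smooth $K$-point on the generic fibre. So $S$ is geometrically irreducible, and $S(K)\ne\varnothing$ by the Lang--Nishimura lemma. The mobile part of $M$ on $S$ has positive selfintersection by Lemma \ref{big}. Thus its general member is smooth and geometrically irreducible, and it has genus $0$ by Lemma \ref{genus}. By Corollary \ref{surf} the surface $S$ is $K$-rational. Therefore $X_\Q$ is $\Q$-rational.

Now put $\ka_0=\Q(\sqrt{-11})$. An element $\gamma\in\operatorname{Gal}(\overline\Q/\ka_0)$ acts on $G$ by an automorphism preserving the character of $V$. The outer automorphisms of $G$ exchange the two five-dimensional characters. So $\gamma(g)=c_\gamma^{-1}gc_\gamma$ for a unique $c_\gamma\in G$. The maps $u\mapsto c_\gamma\gamma(u)$ define a semilinear Galois action on $\overline\Q^5$ which commutes with $G$. By Galois descent we get a representation $V_0$ of the constant group $G$ over $\ka_0$. The elements $c_\gamma$ act trivially on invariants, so
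$$
\Pro(V_0)/G\cong X_\Q\otimes\ka_0.
$$

Up to an automorphism of $G$, any irreducible five-dimensional representation $V$ over $\ka$ is $V_0\otimes\ka$. Hence $\Pro(V)/G$ is $\ka$-rational. The group $G$ acts faithfully on $\Pro(V)$, so $V/G$ is birational to a line bundle over $\Pro(V)/G$. Finally, $V$ is a faithful direct summand of the regular representation. By the no-name lemma (see \cite{CTS}) the field $\ka(G)$ is purely transcendental over $\ka(V)^G$.
\end{proof}

\end{document}
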